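\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbb F}\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}
\newcommand{\fD}{\mathfrak D}\newcommand{\fX}{\mathfrak X_0}
\newcommand{\bQ}{\breve{\Q}}\newcommand{\bK}{\breve K}
\newcommand{\se}{\mathsf e}
\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Tr}{Tr}
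\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\nrd}{nrd}\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}

\title[The $p$-adic valuation of Abel--Jacobi images]{On the $p$-adic valuation of the Abel--Jacobi image of generalised Heegner cycles:\\ split, inert and ramified primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be an imaginary quadratic field and $p$ any prime. We determine the asymptotic valuation of the $p$-adic Abel--Jacobi image of generalised Heegner cycles along the anticyclotomic $\Z_p$-extension of $K$. The cycles lie over a modular or Shimura curve of arbitrary level away from $p$, and in weight two $p$ may divide the level. The formula consists of explicit local terms and one of two $\mu$-invariants, selected by a sign of the character. For eigenforms under the Heegner hypothesis, both invariants vanish outside two explicit exceptional cases. This extends Burungale's theorem on non-triviality modulo odd split primes to inert and ramified primes and to $p=2$.
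\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The conjectures of Beilinson, Bloch and Kato attach to a self-dual motive of sign $-1$ an algebraic cycle with non-zero $p$-adic Abel--Jacobi class. When the motive varies in a $\Z_p$-tower, one can ask how divisible by $p$ the Abel--Jacobi image becomes.

For generalised Heegner cycles over Shimura curves, Burungale answered this question in \cite[Thm.~A and Thm.~6.2]{Bu}. He assumes that $p$ is odd, prime to the level and \emph{split} in the imaginary quadratic field, that the level is square-free, and that the residual Galois representation is absolutely irreducible. The splitting is essential to his method, since it makes the Abel--Jacobi images the values of a bounded $p$-adic $L$-function. In this article we answer the question for all three splitting types.

Let $p$ be a prime. We fix embeddings of $\overline\Q$ in $\C$ and $\C_p$, and write $v$ for the valuation with $v(p)=1$. Let $K$ be an imaginary quadratic field with discriminant $D_K$, ring of integers $\cO_K=\Z+\Z\vartheta$ and quadratic idele class character $\kappa=\prod_l\kappa_l$. Put $\cO_m=\Z+m\cO_K$. Let $\Gamma$ be the Galois group of the anticyclotomic $\Z_p$-extension of $K$, and $\fX$ the set of its finite order characters. The conductor of $\nu\in\fX$ is always written $p^n$.

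Let $B$ be an indefinite quaternion algebra over $\Q$ which contains $K$ and is split at $p$. We allow $B=M_2(\Q)$. Let $f\neq0$ be a cusp form on $B^\times$ of weight $k=r+2\geq2$, with $k$ even if $B$ is a division algebra. Its level is arbitrary away from $p$ and is $\Gamma_1(p^t)$ at $p$. We assume:
\begin{enumerate}
\item[(lev)] $t=0$ or $k=2$.
\end{enumerate}
Fix $0\leq j\leq r$ and a locally constant character $\eta$ of $\A_{K,f}^\times$ with $\eta(\alpha)=\alpha^{r-j}\bar\alpha^{j}$ for $\alpha\in K^\times$. We suppose that $\eta$ is central critical for $f$, and fix an integer $c$ prime to $p$ as in condition (cc) of \S2.2. We study the sums
\[
\AJ(f,\eta\nu)=\sum_{a\in\Pic(\cO_{cp^n})}\eta\nu(a)\,\AJ_p(Z_n(a))\big(\omega_f\wedge\omega_A^j\omega_A'^{\,r-j}\big),
\]
where the $Z_n(a)$ are generalised Heegner cycles of conductor $cp^n$ (cf.~\S2.3). For $k=2$ these are $p$-adic logarithms of twisted Heegner points.

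For large $n$, write $\nu_p(1+p^{n-3}\vartheta)=\exp(2\pi i\xi_\nu/p^3)$ and put
\[
s(\nu)=\kappa_p(p^n\xi_\nu)\in\{\pm1\}.
\]
This sign is $+1$ if $p$ splits and $(-1)^n$ if $p$ is inert. If $p$ ramifies, each sign occurs for half of the characters of a given conductor. Put
\[
\varrho=0,\qquad \varrho=\frac{p}{p^2-1},\qquad \varrho=\frac1{2(p-1)}
\]
in the split, inert and ramified case respectively.

In \S3.1 we form a finite toric sum $f_\eta$ of translates of $f$, and split its $p$-depletion as $f_\eta^++f_\eta^-$ by means of the twist by $\kappa$. Let $\mu^\pm(f,\eta)\in\Q\cup\{\infty\}$ be the valuation of $f_\eta^\pm$ as a $p$-adic modular form. On a modular curve it can be read from $q$-expansions.

\begin{thmA}
Suppose that (lev) holds. As $n\to\infty$ through characters $\nu\in\fX$ of a fixed sign $s(\nu)=s$, we have
\[
v\big(\AJ(f,\eta\nu)\big)-\Big(j+\frac12\Big)n\ \longrightarrow\ v(j!)+\frac{v(D_K)}4+(r-2j)\varrho+\mu^s(f,\eta).
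\]
In particular, if $f_\eta^s\neq0$, then $\AJ(f,\eta\nu)\neq0$ for all but finitely many such $\nu$.
\end{thmA}

Non-triviality modulo $p$ is the vanishing of the last term. Let $N^-$ be the discriminant of $B$.

\begin{thmB}
Let $f$ be a Hecke eigenform of level $\Gamma_1(N^+)$ with eigenvalues $a_l$, scaled to be integral and non-zero modulo $p$ as a $p$-adic modular form. Suppose that $c=1$, that the CM object $A$ has CM by $\cO_K$, and that no prime $l\neq p$ divides both $D_K$ and $N^+N^-$. Then
\[
\mu^+(f,\eta)=\mu^-(f,\eta)=0,
\]
unless one of the following holds:
\begin{enumerate}
\item[(a)] the reduction of $f$ is a locally constant function on the Igusa tower;
\item[(b)] $K$ is unramified outside $p$, and $v(a_l)>0$ for every inert $l\nmid N^+N^-$.
\end{enumerate}
Case (a) cannot occur if $B=M_2(\Q)$, or if $t=0$ and $p-1\nmid k$.
\end{thmB}

Residual irreducibility also excludes (a) (cf.~\cite[Lem.~5.1]{Bu}), and (b) requires $p$ to ramify. At split primes we thus recover \cite[Thm.~6.2]{Bu}, up to the normalisation of the sums. With our conventions, the Gauss sum there has to be accompanied by the factor $p^{-(j+1)n}$ (cf.~\cite[Thm.~4.9]{CH}).

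In case (a) the depletion of $f$ vanishes modulo $p$, so both invariants are positive. For an instance of (b), take Ramanujan's cusp form of weight $12$, $K=\Q(\sqrt{-23})$ and $p=23$. Here $23\mid\tau(m)$ for every quadratic non-residue $m$, while $\tau(1)=1$ and $\tau(5)=23\cdot210$. The two invariants are therefore $0$ and $1$, and the limit in Theorem A does depend on $s$.

For $k=2$ and $\eta=1$, the two theorems give the following.

\begin{cor*}
Let $\Phi:X_0(N)\to E$ parametrise an elliptic curve of conductor $N$, and let $\omega_E$ pull back to the normalised newform. Let $p$ be any prime, and suppose that the primes $l\neq p$ dividing $N$ split in $K$. Let $x_n$ be a Heegner point of conductor $p^n$ as in \S2.2. Unless (b) holds,
\[
v\Big(\sum_{\sigma\in\Pic(\cO_{p^n})}\nu(\sigma)\log_{\omega_E}\Phi(x_n^\sigma)\Big)=\frac n2+\frac{v(D_K)}4+o(1).
\]
\end{cor*}

At odd inert primes we also determine the shape of the error term.

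\begin{thmC}
Suppose that $p$ is odd and inert in $K$, that $t=0$, and that $f_\eta^s\neq0$. There is $\lambda^s\in\Q$ such that, for all large $n$ with $(-1)^n=s$ and all $\nu$ of conductor $p^n$,
\[
v\big(\AJ(f,\eta\nu)\big)=\Big(j+\frac12\Big)n+v(j!)+\frac{(r-2j)p}{p^2-1}+\mu^s(f,\eta)+\frac{\lambda^s}{p^n}.
\]
\end{thmC}

The proofs use no $p$-adic $L$-function. They have three ingredients.

First, CM points of conductor $p^n$ approach the boundary of their residue disc. Over an ultrapower of $\C_p$ they define an ordinary point, even when each of them is supersingular. Serre--Tate theory at that point computes the limit of certain short sums of Abel--Jacobi images (Proposition \ref{limit}).

Second, the translates of the limit point under irrational elements of $\cO_{K,p}^\times$ are algebraically independent modulo $p$ (Theorem \ref{indep}). This rules out cancellation among the short sums.

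Third, the remaining long sum is a resolvent in a local $\Z_p$-extension. On the relevant subspace it raises valuations by $n/2+v(D_K)/4+o(1)$ (Proposition \ref{exact}). Duality determines only the sum of the valuations for a character and its inverse, and at a ramified prime the two need not be Galois conjugate. We separate them by placing both in one irreducible analytic family (Lemma \ref{sqrt}).

We now turn to earlier work. The cycles and their Abel--Jacobi images are due to Bertolini--Darmon--Prasanna \cite{BDP} and Brooks \cite{Br}. At split primes, Hsieh \cite{Hs} and Burungale \cite{Bu} studied the $\mu$-invariant following Hida \cite{Hi}. Our second ingredient is a version of Hida's independence which allows a supersingular base point. Its proof uses $l$-adic monodromy in the manner of Chai \cite{Ch} and Edixhoven \cite{Ed}. Cornut--Vatsal \cite{CV} and Aflalo--Nekov\'a\v r \cite{AN} proved the non-triviality of Heegner points with no splitting hypothesis, and we borrow from \cite{CV} the separation of the rational torsion of the Galois group. The non-vanishing of logarithms of non-torsion points is studied in \cite{BSW}. These last three works do not give valuations.

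At non-split primes, Andreatta--Iovita \cite{AI} and Fan--Wan \cite{FW} exploit the nearness of CM points to the ordinary locus to prove $p$-adic Waldspurger formulae. Burungale--Kobayashi--Ota \cite{BKO} determined the valuation of local resolvents over an unramified base for odd $p$. They deduced a formula like Theorem C for Hecke $L$-values (see also \cite{BHKO}, and \cite{BKNO} for CM Iwasawa theory at ramified primes). Their work is the model for \S5, and we use their theorem in the proof of Theorem C. We know of no earlier valuation formula for generalised Heegner cycles along a non-split tower.

Two restrictions remain. We do not treat the cycles when $k>2$ and $p$ divides the level. Hypothesis (lev) enters only in Lemma \ref{AJ}, which identifies Abel--Jacobi images with integrals. We also prove the exact error term only in the setting of Theorem C.

The cycles are introduced in \S2. The three ingredients occupy \S3, \S4 and \S5, and the theorems are proved in \S6.

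\medskip\noindent\textbf{Notation.}
Let $\F=\overline\F_p$, $W=W(\F)$, $\bQ=W[1/p]$ and $\bK=K\bQ\subset\C_p$. Modular forms have coefficients in a finite extension of $\bQ$, and reduction modulo $p$ means reduction modulo the maximal ideal. For a finite extension $L/\bQ$, we write $\fD_L$ for its different and $\pi_L$ for a uniformiser. A superscript $(p)$ on an adelic object omits the component at $p$. Throughout,
\[
w=r-2j,\qquad M=p^{t+3},\qquad c_n=\frac n2+\frac{v(D_K)}4 .
\]

\section{Shimura curves}

In this section we describe the CM points and express $\AJ(f,\eta\nu)$ through integrals on discs.

\subsection{Setup}
Fix a maximal order $\cO_B$ and an isomorphism $\cO_B\otimes\Z_p\simeq M_2(\Z_p)$. A test object is an elliptic curve if $B=M_2(\Q)$, and an abelian surface with $\cO_B$-action otherwise. It has a $p$-divisible group $G$ of height two and dimension one, cut out by an idempotent in the second case. The de Rham module $\cH$ of $G$ has a Hodge line $\underline\omega$ and a perfect alternating pairing. For a quasi-isogeny $\varphi$, let $\varphi_*$ be the adjoint of $\varphi^*$. The pairing on $\Sym^r\cH$ is normalised by $\langle x^r,y_1\cdots y_r\rangle=\prod_i\langle x,y_i\rangle$.

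Let $X^0_{/W}$ be the smooth curve classifying test objects with full level $N$ structure. Here $N\geq4$ is prime to $p$ and divisible by the prime-to-$p$ part of $D_K$, and we enlarge it when convenient. Let $X\to X^0_{/\bQ}$ classify surjections $T_pG\to\Z/p^t$. Over the ordinary locus, the surjections which kill the connected part form the Igusa curve of level $p^t$, a finite \'etale cover.

A cusp form $g$ of weight $k$ is a section $\omega_g$ of $\underline\omega^r\otimes\Omega^1_X$. For $\tau\in(B\otimes\A_f^{(p)})^\times$ or $\tau\in\Z_p^\times$, we write $g|\tau$ for its pull-back under translation of the level structure by $\tau$.

\subsection{CM points}
Let $A$ be a test object with CM by an order of $K$ which is maximal at $p$, together with a full prime-to-$p$ level structure. It has a model over $\cO_{\bK}$, the canonical lift of its reduction. Let $\omega_A$ generate its Hodge line, on which we let $K$ act through $K\subset\bK$. Let $\omega_A'\in\cH(A)\otimes\Q$ be the other eigenvector of $K$, with $\langle\omega_A,\omega_A'\rangle=1$. We identify $T_pG$ with $\cO_{K,p}$.

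For $n\geq t$, let $\varphi_n:A\to A_n$ be the cyclic $p^n$-isogeny given by the lattice
\[
\Z_p\se_1+\Z_p\se_2\supset\cO_{K,p},\qquad \se_1=p^{-n},\quad \se_2=\vartheta .
\]
The coefficient of $\se_1$ modulo $p^t$ is a level structure, so we obtain a point $x_n$ of $X$. Translating the lattice and the level structures by $a\in\A_{K,f}^\times$ gives a point $x_n(a)$, and a quasi-isogeny $\varphi_{n,a}$ from $A$ to the object at that point. The level structure of $A$ makes $\A_{K,f}^{(p)\times}$ act by Hecke translations. Our condition on $\eta$ and $c$ is
\begin{enumerate}
\item[(cc)] $\eta(\tau)f|\tau=f$ for all $\tau\in S:=\Z_p^\times\times(\cO_c\otimes\widehat\Z^{(p)})^\times$.
\end{enumerate}
Put $\cG=\A_{K,f}^\times/K^\times S=\varprojlim\cG_n$, where $\cG_n=\Pic(\cO_{cp^n})$.

The absolute Galois group of $\bK$ acts on $T_pG$ by a character $\psi$, and
\[
\sigma x_n(a)=x_n(\psi(\sigma)a).
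\]
The image of $\psi$ is $\Z_p^\times\times1$ if $p$ splits, and $\cO_{K,p}^\times$ otherwise. Let $L_n/\bK$ be the field of definition of $(x_n,\varphi_n)$. Its Galois group $G_n$ is the image of $\psi$ modulo the units lying in $1+p^t\Z_p+p^n\cO_{K,p}$.

Write $\varprojlim G_n=\Delta\times\Gamma_1$, with $\Delta$ finite and $\Gamma_1\simeq\Z_p$. For large $n$ we have
\[
G_n=\Delta\times\Gamma_1/\Gamma_1^{p^m},\qquad \cG_n=\cG/\Gamma_1^{p^m},
\]
where $n-m$ is constant. The $p$-part of $\Delta$ is killed by $M$. Indeed, $a\mapsto a/\bar a$ maps $\Delta$ to roots of unity of $K_p$, with kernel inside $(\Z/p^t)^\times$. Let $H$ be the subgroup of order $M$ of $\Gamma_1/\Gamma_1^{p^m}$. It is generated by
\[
\gamma_n=1+p^n\vartheta/M .
\]

Let $\omega_n$ generate the Hodge line of $A_n$ over $\cO_{L_n}$, and write $\varphi_n^*\omega_n=\rho_n\omega_A$. Then
\begin{equation}\label{rho}
v(\rho_n)=\varrho\,(1-p^{-n}).
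\end{equation}
If $p$ splits, this holds because $\varphi_n$ is \'etale. Otherwise $G$ is a Lubin--Tate group, and $v(\rho_n)$ is the sum of the valuations of the non-zero points of $\ker\varphi_n$. The $(p-1)p^{i-1}$ points of order $p^i$ have valuation $1/((p^2-1)p^{2i-2})$ in the inert case and $1/(2(p-1)p^{2i-1})$ in the ramified case. Summing gives \eqref{rho}.

Put $\omega_n'=\rho_n^{-1}\varphi_{n*}\omega_A'$. Then $\langle\omega_n,\omega_n'\rangle=1$ and $\varphi_{n*}\omega_A=p^n\rho_n^{-1}\omega_n$. Hence, for $\beta=\omega_A^j\omega_A'^{\,r-j}$,
\begin{equation}\label{push}
\varphi_{n*}\beta=p^{nj}\rho_n^{w}\,\omega_n^j\omega_n'^{\,r-j}.
\end{equation}

\subsection{Generalised Heegner cycles}
Let $\mathcal W\to X$ be the Kuga--Sato variety of relative dimension $r$, and $A^{[r]}$ the power of $A$ of dimension $r$. When $\varphi_{n,a}$ is an isogeny, its graph defines a cycle $Z_n(a)$ on $\mathcal W\times A^{[r]}$. We regard $\omega_g\wedge\beta$ as a class in $\mathrm{Fil}^{r+1}H^{2r+1}_{dR}(\mathcal W\times A^{[r]})$, as in \cite{BDP,Br}.

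Let $h\in H$. The isogenies $\varphi_{n,a}$ and $\varphi_{n,ah}$ are conjugate under inertia, so they have the same reduction. The points $x_n(a)$ and $x_n(ah)$ lie in one open disc of $X^{an}$. For $t=0$ this is a residue disc. For $t>0$ and large $n$, the disc is constructed in \S3.2. Under (lev), $Z_n(ah)-Z_n(a)$ is therefore homologically trivial. Put
\[
I_n(g,a,h)=\int_{x_n(a)}^{x_n(ah)}\big\langle\omega_g,(\varphi_{n,a*}\beta)^\nabla\big\rangle .
\]
Here the superscript $\nabla$ denotes horizontal extension to the disc, and the integral is that of a convergent power series. The horizontal section takes the value $\varphi_{n,ah*}\beta$ at $x_n(ah)$.

\begin{lm}\label{AJ}
Under (lev), and up to a fixed unit depending on conventions,
\[
\AJ_p\big(Z_n(ah)-Z_n(a)\big)(\omega_g\wedge\beta)=I_n(g,a,h).
\]
\end{lm}

\begin{proof}
For $r=0$, the abelian logarithm restricts to an analytic primitive of $\omega_g$ on every open disc, whatever the reduction of the curve (cf.~\cite[\S3]{KRZ}).

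For $t=0$, this is the difference of two instances of the formula of \cite[Prop.~3.18 and 3.21]{BDP} and \cite[\S\S6--7]{Br}. It is used for $p$-power conductors in \cite{CH} and \cite[\S7]{AI}. We recall why the tame level and the ramification of the base field play no role.

The variety $\mathcal W\times A^{[r]}$ has good reduction. The two cycles are the images of embeddings $i_0,i_1$ of $A^{[r]}$ which agree on the special fibre. By Besser's theorem \cite[Thm.~1.2]{Be}, valid over any finite extension of $\Q_p$, the left side is the trace of $i_1^*\widetilde\Theta-i_0^*\widetilde\Theta$. Here $\widetilde\Theta$ is any lift of $\Theta=\omega_g\wedge\beta$ to finite polynomial cohomology.

Both embeddings factor through the tube lying over a residue disc. On that tube $\Theta=d(F\wedge\beta)$, where $F$ is an analytic section of $\Sym^r\cH$ with $\nabla F=\omega_g$. This primitive gives a second lift of $\Theta$ on the tube. Its pull-back along the graph of $\varphi$ at $x$ has trace $\langle F(x),\varphi_*\beta\rangle$. The two lifts differ by a class coming from the rigid cohomology of the special fibre of the tube, on which $i_0^*=i_1^*$. The formula follows.
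\end{proof}

For $\alpha\in K^\times$, and for $\tau$ in $\A_{K,f}^{(p)\times}$ or $\Z_p^\times$, the definition gives
\[
I_n(g,\alpha a,h)=\eta(\alpha)^{-1}I_n(g,a,h),\qquad I_n(g,a\tau,h)=I_n(g|\tau,a,h).
\]
Let $\chi=\eta\nu$ with $n$ large. By (cc), it restricts to a character of $G_n$, which is faithful on $\Gamma_1/\Gamma_1^{p^m}$. The precise meaning of the sum in the introduction is
\[
\AJ(f,\chi)=\sum_{a\in\cG_n/H}\chi(a)\,\AJ_p\Big(\sum_{h\in H}\chi(h)Z_n(ah)\Big)(\omega_f\wedge\beta).
\]
The inner cycle is already homologically trivial. The usual trivialisations, by a projector fixing $\omega_f\wedge\beta$ or by the Hodge class, do not change this value.

We have $\bK\subset\bQ(\mu_M)$, and $\Xi=\Gal(\bQ(\mu_M)/\bK)$ is the kernel of $\kappa_p$ on $(\Z/M)^\times$. Consider the idempotent
\[
\Pi=\sum_{h\in H}\Pi_h\,h=\frac1M\sum_{b\in\Xi}\sum_{h\in H}\chi(h)^b\,h\ \in\bK[H],
\]
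and the short sums
\[
Y_n(g,a)=\sum_{h\in H}\Pi_h\,I_n(g,a,h).
\]
Since $\sum\Pi_h=0$ and $\sum\Pi_h\chi(h)^{-1}=1$, we have, up to the unit of Lemma \ref{AJ},
\begin{equation}\label{sum}
\AJ(f,\chi)=\sum_{a\in\cG_n}\chi(a)Y_n(f,a).
\end{equation}
If $g$ is defined over $\bQ$, then
\begin{equation}\label{gal}
Y_n(g,a)\in\Pi L_n,\qquad \sigma Y_n(g,a)=Y_n(g,\psi(\sigma)a).
\end{equation}
For the first assertion, note that $h\mapsto I_n(g,a,h)$ is a cocycle with values in $L_n$. It is thus of the form $hy-y$, and $Y_n(g,a)=\Pi y$.

\section{Serre--Tate deformation space}

In this section we define the invariants $\mu^\pm$ and compute the limit of the short sums. For Serre--Tate theory we refer to \cite{Ka} and \cite[\S4]{Br}.

\subsection{Twisting operators}
A $p$-adic modular form $g$ is a function on the Igusa tower. Let $\mu(g)$ be its minimal valuation, taken over all components. On the residue disc of an ordinary point with Serre--Tate parameter $q_0$, it has an expansion
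\[
g(q)=\int_{\Z_p}(q/q_0)^\xi\,dm_g(\xi)
\]
for a bounded measure $m_g$. Let $\theta=q\,d/dq$. For a continuous function $\phi:\Z_p\to\Z_p$, the operator $\phi(\theta)$ multiplies $m_g$ by $\phi$. It preserves integrality. The depletion of $g$ is $g^\flat=\mathbf 1_{\Z_p^\times}(\theta)g$. A locally constant function has $m_g$ supported at $0$. Hence a depleted form which is constant modulo $p$ on a component vanishes modulo $p$ there.

Write $y\in\A_f^\times$ as $y_\Q y^0$, with $y_\Q\in\Q_{>0}$ and $y^0\in\widehat\Z^\times$, and put $\kappa'(y)=\prod_{l\ne p}\kappa_l(y^0_l)$. The geometric components of $X$ are permuted through the reduced norm. They carry a function $\varepsilon$ with values $\pm1$ such that
\[
\varepsilon(x\tau)=\kappa'(\nrd\tau)\,\varepsilon(x).
\]
It is unique up to a sign, which we fix in \eqref{eps}. On each component, let
\[
g^\pm=\mathbf 1_{\{\xi\in\Z_p^\times:\ \kappa_p(\xi)=\pm\varepsilon\}}(\theta)\,g ,
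\]
so that $g^\flat=g^++g^-$. A change of Igusa trivialisation multiplies $\xi$ by a square. Thus $g^\pm$ has weight $k$, and $\theta^{-1-j}g^\pm$ has weight $w$. The two have the same valuation on every component.

Let $\tau$ be prime to $p$ with reduced norm $y$. Translation by $\tau$ multiplies $\xi$ by $y_\Q^{\pm1}$, the degree of the corresponding quasi-isogeny. As $\kappa'(y)\kappa_p(y_\Q)=\kappa(y)$, we get
\begin{equation}\label{hecke}
(g|\tau)^s=g^{s\kappa(\nrd\tau)}|\tau .
\end{equation}
In particular, $g\mapsto g^s$ commutes with $\A_{K,f}^{(p)\times}$.

Let $\cT$ be the torsion subgroup of $\cG$, so that $\cG/\cT=\Gamma$. Let $\cT_0\subset\cT$ consist of the classes represented by prime-to-$p$ ideles. Using such representatives, we define
\[
f_\eta=\sum_{\tau\in\cT_0}\eta(\tau)f|\tau,\qquad \mu^\pm(f,\eta)=\mu(f_\eta^\pm).
\]

\subsection{The limit of the CM points}
Fix a non-principal ultrafilter $\cU$ on $\fX$. Limits in this section are taken along $\cU$, and $n\to\infty$. Let $\Omega$ be the ring of bounded families in $\C_p$ modulo those tending to zero. It is a complete algebraically closed valued field. A family with values in a finite set may be assumed constant. This applies to $s=s(\nu)$ and to $\chi(\gamma_n)$.

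The reduction of $\varphi_n$ is the $n$-th iterate of Verschiebung, up to isomorphism. So the reduction of $x_n$ in $X^0(\F)$, with its action of $K$, is periodic in $n$. We may assume that it is a fixed point $\bar x$.

Choose an \'etale coordinate $u$ and a generator $\omega$ of $\underline\omega$ near $\bar x$, both over $W$, and take $\omega_n=\omega(x_n)$. The group $\cO_{K,p}^\times$ acts on the $p$-divisible group at $\bar x$, and so on its deformation space $\mathrm{Spf}\,W[[u]]$. We write $[a]$ for this action, normalised so that $[a]x_n=x_n(a)$ in $X^0$.

For large $n$, $u_n=u(x_n)$ is a uniformiser of the local ring class field of conductor $p^n$ over $\bK$. This is \cite[Prop.~5.3]{Gr} in the non-split case and Serre--Tate theory in the split case. Thus $v(u_n)\to0$. The family $(u_n)$ is a unit of $\cO_\Omega$, and evaluation at it embeds $\F((u))$ in the residue field of $\Omega$. Let $x_\infty\in X(\Omega)$ be the limit of the $x_n$. Isogenies of fixed degree, and the basis $\se_1,\se_2$ modulo any fixed power of $p$, pass to the limit.

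\begin{lm}\label{point}
The following assertions hold.
\begin{enumerate}
\item The point $x_\infty$ is ordinary, and $\se_2$ spans the Tate module of the connected part. In particular $x_\infty$ lies on the Igusa curve.
\item The vectors $\omega_n'$ are bounded, and their limit spans the unit root line.
\item Normalise the Serre--Tate coordinate by $\se_1$, and put $q_0=q(x_\infty)$. The limit of $x_n(\gamma_n^b)$ lies in the residue disc of $x_\infty$ and has parameter $\zeta^bq_0$. Here $\zeta$ is a primitive $M$-th root of unity independent of $\cU$.
\end{enumerate}
\end{lm}

\begin{proof}
The point $x_\infty$ reduces to a generic point of $X^0_\F$, so it is ordinary. Let $\varphi_{n,i}^\vee:A_n\to A_{n-i}$ be the quotient by $p^{-i}\se_2$. It acts on the Hodge line by $p^i\rho_{n-i}/\rho_n$. By \eqref{rho}, the valuation of this number tends to $i$. So the limit isogeny is the quotient by $\mu_{p^i}$, which proves (1).

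The map $\varphi_{n*}$ is pull-back by the dual of $\varphi_n$, which factors through every $\varphi_{n,i}^\vee$. Since $v(\rho_n)$ is bounded, there is a constant $C$, independent of $n$ and $i$, with
\[
p^C\omega_n'\in(\varphi_{n,i}^\vee)^*\cH(A_{n-i}).
\]
In the limit, the right side lies in the unit root line modulo $p^i$. Letting $i$ grow, and using $\langle\omega_n,\omega_n'\rangle=1$, we obtain (2).

For large $n$, the lattice of $x_n(\gamma_n^b)$ has the basis $\se_1+(b/M)\se_2,\ \se_2$. This modification preserves the connected and \'etale parts of the limit. It multiplies the Serre--Tate parameter by $\zeta^b$, where $\zeta^{\pm1}$ is the Weil pairing of $\se_1$ and $\se_2$ at level $M$. That pairing equals the pairing of $1$ and $\vartheta$ on $A$. This proves (3).
\end{proof}

Write $\zeta^{\xi_0}=\exp(2\pi i/M)$. Since $\varepsilon(x_{n+1})=\kappa_p(p)\varepsilon(x_n)$, we can fix the sign of $\varepsilon$ by
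\begin{equation}\label{eps}
\varepsilon(x_n)=\kappa_p(-\xi_0p^n).
\end{equation}

By (3), there is $R_0<1$ with $|u(x_n(h))-u_n|\leq R_0$ for all $h\in H$ and $\cU$-almost all $\nu$. Fix $R_0<R_1<1$. We claim that $X\to X^0$ has a section through $x_n$ over the disc $|u-u_n|\leq R_1$, on which a given form is bounded independently of $n$.

Indeed, near the generic point of the special fibre, the Igusa curve is given by a monic equation with invertible derivative. A function on $X^0$ which is integral near $\bar x$ and non-zero modulo $p$ has absolute value $|u_n|^{O(1)}\to1$ on our disc. Hensel's lemma therefore gives the section and the bound. By (3), the section passes through every $x_n(h)$. As $\cU$ is arbitrary, these discs and their Galois and Hecke translates provide the discs used in \S2.3 for all large $n$.

\subsection{The limit of the short sums}
Put
\[
P_n=j!\,p^{nj}\rho_n^w\in L_n^\times .
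\]
Let $\Ha$ be the Hasse invariant divided by $\omega^{p-1}$.

\begin{prop}\label{limit}
Let $g$ be a cusp form over $\bQ$ and let $a=\psi(\sigma)$. Then
\[
\lim\frac{Y_n(g,a)}{P_n}=\pm J_a^{w}\cdot\frac{\theta^{-1-j}g^{s}}{\omega^{w}}(\sigma x_\infty),\qquad J_a=\lim\frac{\sigma\rho_n}{\rho_n},
\]
with a sign independent of $g$ and $a$. The reduction of $J_a$ is a unit of $\F[[u]]$ determined by $a$ and the data at $\bar x$. In the residue field,
\begin{equation}\label{hasse}
J_a^{p-1}\Ha(\sigma x_\infty)\in\F^\times\Ha(x_\infty).
\end{equation}
\end{prop}

\begin{proof}
We first take $a=1$. The Gauss--Manin connection is a convergent isocrystal. Hence the matrices of $\nabla_{d/du}^i/i!$ have Gauss norm $O(R_1^{-i})$. The Taylor series at $x_n$ of
\[
\big\langle\omega_g,(\omega_n^j\omega_n'^{\,r-j})^\nabla\big\rangle
\]
and of its primitive thus converge on $|u-u_n|\leq R_0$, uniformly in $n$. So integration commutes with passage to the limit.

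On the Serre--Tate disc of $x_\infty$, $\cH$ has a symplectic basis $\omega_{can},\omega'_{can}$. Here $\omega_{can}'$ is horizontal and spans the unit root line, and
\[
\nabla\omega_{can}=\pm\,\omega_{can}'\,dq/q,\qquad \omega_g=g(q)\,\omega_{can}^r\,dq/q .
\]
By Lemma \ref{point}(2), $\lim\omega_n=z\,\omega_{can}$ and $\lim\omega_n'=z^{-1}\omega_{can}'$ for a unit $z$. Using \eqref{push} and Lemma \ref{point}(3), we obtain
\begin{align*}
\lim\frac{I_n(g,1,\gamma_n^b)}{P_n}
&=\pm\frac{z^{-w}}{j!}\int_{q_0}^{\zeta^bq_0}g(q)\log^j(q/q_0)\,\frac{dq}q\\
&=\pm z^{-w}\int_{\Z_p}\frac{\zeta^{b\xi}-1}{\xi^{j+1}}\,dm_g(\xi).
\end{align*}
The last integrand is taken to be $0$ on $M\Z_p$. The second equality holds for $g=(q/q_0)^\xi$ by integration by parts, because $\log\zeta=0$. It holds in general by weak continuity in the measure.

We now multiply by $\Pi_{\gamma_n^b}$ and sum over $b$. We have $\chi(\gamma_n)=\zeta^{\xi_0\xi_\nu}$ for a suitable lift of $\xi_\nu$ modulo $M$. So the factor $\zeta^{b\xi}-1$ is replaced by the characteristic function of $-\xi_0\xi_\nu\Xi$. By \eqref{eps}, this is the set of units $\xi$ with $\kappa_p(\xi)=s\,\varepsilon(x_\infty)$. This proves the formula for $a=1$. The general case follows from \eqref{gal}.

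The universal $p$-divisible group is canonically isomorphic to its pull-back by $[a]$. Under this isomorphism $[a]^*\omega=J(u)\omega$ with $J\in W[[u]]^\times$. At $x_n$, the isomorphism carries $\varphi_n$ to $\varphi_{n,a}\circ a$. Hence $\sigma\rho_n/\rho_n=a^{-1}J(u_n)$, where $a$ is viewed in $\cO_{\bK}^\times$ through its action on $\omega_A$. Since isomorphisms preserve the Hasse invariant, \eqref{hasse} follows.
\end{proof}

\section{Linear independence}

In this section we prove the independence of the translates of the limit point modulo $p$. The point $\bar x$ may be ordinary or supersingular. Let $\bar A$ be its test object, and $F_X\subset\F((u))$ the function field of its component.

\begin{thm}\label{indep}
Let $a_1,\dots,a_e\in\cO_{K,p}^\times$ be pairwise distinct modulo $K^\times\Q_p^\times$. Then the subfields $[a_i]^*F_X$ of $\F((u))$ are algebraically independent over $\F$.
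\end{thm}

Let $\cA$ be the universal object over $\F[[u]]$ and put $\cA_i=[a_i]^*\cA$. Homomorphisms are understood to be $\cO_B$-linear.

\begin{lm}\label{isog}
Over an algebraic closure of $\F((u))$, the $\cA_i$ are pairwise non-isogenous and have endomorphism ring $\Z$.
\end{lm}

\begin{proof}
Let $R$ be the valuation ring of a finite extension of $\F((u))$. We first show that the $p$-divisible group $G$ of $\cA_{/R}$ has endomorphism ring $\Z_p$. If $\bar x$ is ordinary, this holds because the Serre--Tate parameter is not a root of unity. If $\bar x$ is supersingular, the ring embeds in a division algebra, so its non-zero elements are isogenies. An endomorphism acts by a scalar on the \'etale quotient of the generic fibre. Its difference with that scalar is not an isogeny, and so is zero.

An isogeny $\cA_i\to\cA_{i'}$ extends to some $R$ and reduces to an isogeny $\alpha$ of $\bar A$. By construction, $(a_i/a_{i'})^{\pm1}$ lifts to an isomorphism between the two $p$-divisible groups. The previous paragraph gives $\alpha\in\Q_p^\times(a_i/a_{i'})^{\pm1}$. Thus $\alpha$ commutes with $K$, which is its own centraliser in the endomorphism algebra of $\bar A$. So $\alpha\in K^\times$. This forces $i=i'$, and then $\alpha\in\Q$.
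\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
Let $F$ be the compositum of the fields $[a_i]^*F_X$. Choose a prime $l\nmid pNN^-$ which splits in $K$. Since $\F[[u]]$ is strictly henselian, the rank two $l$-adic Tate modules of the $\cA_i$ are all identified with that of $\bar A$. We obtain an $\F((u))$-valued point $P$ of the $e$-th power of the curve of level $Nl^\infty$. Let $\mathcal M\subset\SL_2(\Z_l)^e$ be the image of the absolute Galois group of $F$.

We claim that $\mathcal M$ is open. Its projections to the factors are open, because curves of level prime to $p$ have the same components in characteristics $0$ and $p$. Suppose that its Lie algebra is not $\mathfrak{sl}_2^e$. By Goursat's lemma, the projection to some pair of factors is then the graph of an automorphism. So two of the rational Tate modules are isomorphic under an open subgroup of $\mathcal M$.

Descend to a field finitely generated over $\F_p$. Its Galois group acts on the line of these intertwiners by a character. The square of the character is trivial, as both determinants are cyclotomic. So the two Tate modules are isomorphic over a finite extension. Tate's isogeny conjecture holds over finitely generated fields of positive characteristic, by Zarhin and Mori (cf.~\cite{Za}). Hence two of the $\cA_i$ are isogenous, contrary to Lemma \ref{isog}. This proves the claim.

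Let $\Sigma\subset\GL_2(\Q_l)^e$ be the stabiliser of the scheme-theoretic point underlying $P$. It contains $\mathcal M$. Choose an endomorphism $\alpha\in K$ of $\bar A$ which generates a positive power of one prime above $l$ and acts trivially on $\bar A[N]$. The automorphism $[\alpha]$ of $\F[[u]]$ commutes with the $[a_i]$. Up to inversion, it replaces a deformation by its quotient by the lift of $\ker\alpha$. It therefore moves $P$ by the Hecke translation $(\alpha,\dots,\alpha)^{\pm1}$. An automorphism of the field of values does not change the underlying point, so this element lies in $\Sigma$.

The two eigenvalues of $\alpha$ have different $l$-adic valuations. Conjugating small unipotent elements of $\mathcal M$ by its powers, we see that $\Sigma$ contains two opposite unipotent subgroups in each factor. Hence $\Sigma\supset\SL_2(\Q_l)^e$.

By Lemma \ref{isog}, the $\SL_2(\Q_l)$-orbit of each coordinate of $P$ has infinite image at level $N$. Thus the Zariski closure of the image of $P$ in $(X^0_\F)^e$ contains a product of $e$ infinite sets of geometric points. It has dimension $e$, as required.
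\end{proof}

\section{Local resolvents}

In this section $\chi$ is any character of $G_n$ which is faithful on $\Gamma_1/\Gamma_1^{p^m}$. We determine the valuation of
\[
R(y)=R_\chi(y)=\sum_{\sigma\in\Gamma_1/\Gamma_1^{p^m}}\chi(\sigma)\,\sigma y\qquad(y\in L_n).
\]
The terms $o(1)$ are uniform in $\chi$ and $y$.

For large $i\leq n$, a proportion $(1-1/p)p^{i-n}$ of the characters of $G_n$ have conductor $p^i\cO_{\bK}$. The conductor-discriminant formula gives
\begin{equation}\label{diff}
v(\fD_{L_n})=2c_n-\frac1{p-1}+o(1).
\end{equation}
We shall also use Tate's theorem \cite[\S3.2]{Ta}: after base change to the layers of a ramified $\Z_p$-extension, the valuation of the different of a fixed finite extension tends to $0$.

\subsection{Square root cancellation}

\begin{lm}\label{sqrt}
Let $F_0$ be a finite extension of $\bQ(\mu_p)$. Let $F/F_0$ be cyclic of $p$-power degree $d$, with generator $\gamma$ and norm $\mathrm N$. Let $y$ be a principal unit of $F$, and let $z\in\C_p$ satisfy $z^d\,\mathrm Ny=1$. Then
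\[
v\Big(\sum_{b=0}^{d-1}z^b\prod_{i=0}^{b-1}\gamma^iy\Big)\geq\frac{v(\fD_{F/F_0})-v(\pi_{F_0})}2 .
\]
\end{lm}

\begin{proof}
Write $\pi_0=\pi_{F_0}$. For variables $T=(T_1,\dots,T_d)$, put $Q(T)=1+\sum_iT_i\pi_F^i$. Every principal unit of $F$ is a value of $Q$ on $\cO_{F_0}^d$. With a second set of variables $T'$, put
\[
\mathbf y=Q(T)/Q(T')\in\cO_F\langle T,T'\rangle^\times .
\]
We let $\gamma$ act on the coefficients. Let $\mathcal E_0$ and $\mathcal E$ be the completions of $F_0(T,T')$ and $\C_p(T,T')$ for the Gauss valuation.

We claim that $\mathrm N\mathbf y$ is not a $p$-th power in $\mathcal E$. If it were, Hensel's lemma would give a $p$-th root in a finite constant extension of $\mathcal E_0$. By Kummer theory, $\mathrm N\mathbf y=a\,\mathbf x^p$ with $a\in F_0^\times$ and $\mathbf x\in\mathcal E_0^\times$. We may take $a$ and $\mathbf x$ to be units. The reduction of $\mathbf x$ is then constant, so we may take both to be $\equiv1\bmod\pi_0$. It follows that $\mathrm N\mathbf y\equiv a\bmod\pi_0^2$. But the coefficient of $T_1^d$ in $\mathrm N\mathbf y$ is the uniformiser $\mathrm N\pi_F$. This proves the claim.

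Consider the algebra
\[
\mathcal B=\C_p\langle T,T'\rangle[\mathbf z]/(\mathbf z^d\,\mathrm N\mathbf y-1).
\]
By the claim, $\mathcal B\otimes\mathcal E$ is a field, to which the valuation extends uniquely. The valuation is therefore preserved by the $\C_p$-linear involution $*$ which exchanges $T$ and $T'$ and inverts $\mathbf z$.

Put $\mathbf y_b=\mathbf z^b\prod_{i<b}\gamma^i\mathbf y$. It depends only on $b$ modulo $d$, and $\mathbf y_b^*=\mathbf y_b^{-1}$. For $\mathbf s=\sum_{b\bmod d}\mathbf y_b$ we obtain
\[
\mathbf s\,\mathbf s^*=\sum_{h=0}^{d-1}\sum_{b\bmod d}\frac{\mathbf y_{b+h}}{\mathbf y_b}=\sum_{h=0}^{d-1}\mathbf z^h\,\Tr_{F/F_0}\Big(\prod_{i<h}\gamma^i\mathbf y\Big).
\]
Hence $2v(\mathbf s)\geq v(\fD_{F/F_0})-v(\pi_0)$.

The $i$-th coefficient of the characteristic polynomial of $\mathbf s$ lies in $\C_p\langle T,T'\rangle$ and has Gauss valuation at least $i\,v(\mathbf s)$. So every specialisation of $\mathbf s$ has valuation at least $v(\mathbf s)$. We specialise at $Q(T)=y$, $T'=0$ and $\mathbf z=z$.
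\end{proof}

\begin{prop}\label{lower}
For all $y\in L_n$, we have $v(Ry)\geq v(y)+c_n-o(1)$.
\end{prop}

\begin{proof}
Fix a large integer $i$. Let $F_0=L_\infty^{\Gamma_1}(\mu_{p^i})$, where $L_\infty=\bigcup L_n$, and let $F_n=F_0L_n$. For large $n$, $\Gal(F_n/F_0)$ is a subgroup of $\Gamma_1/\Gamma_1^{p^m}$, with generator $\gamma$ say. Its subgroup of order $p^i$ has fixed field $F=F_{n-i}$. Splitting $Ry$ into cosets, it suffices to bound the sum over $\Gal(F_n/F_0)$.

Put $y_1=\sum_{\sigma\in\Gal(F_n/F)}\chi(\sigma)\sigma y$, which we may assume non-zero. Since $\mu_{p^i}\subset F_0$, there is $x\in F_n^\times$ with $\sigma x=\chi(\sigma)x$ for these $\sigma$. Then $y_1=x^{-1}\Tr_{F_n/F}(xy)$, so
\[
v(y_1)\geq v(y)+v(\fD_{F_n/F})-v(\pi_F).
\]
The element $y_2=\gamma y_1/y_1$ lies in $F$. It is a principal unit, because $\gamma$ has $p$-power order. With $d=[F:F_0]$, our sum equals
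\[
y_1\sum_{b=0}^{d-1}\chi(\gamma)^b\prod_{b'<b}\gamma^{b'}y_2 ,
\]
and $\chi(\gamma)^d\,\mathrm Ny_2=1$. So Lemma \ref{sqrt} applies.

By \eqref{diff} and Tate's theorem, as $n\to\infty$,
\[
v(\fD_{F_n/F})=i+o(1),\qquad v(\fD_F)=2c_n-i-\frac1{p-1}+o(1).
\]
By Tate's theorem for the cyclotomic tower, $v(\fD_{F_0})+v(\pi_{F_0})=i-\frac1{p-1}+\epsilon_i$, where $\epsilon_i\to0$. The valuation of the sum is thus at least
\[
v(y)+i+\tfrac12(2c_n-2i-\epsilon_i)-o(1)=v(y)+c_n-\tfrac12\epsilon_i-o(1).
\]
We let $i\to\infty$.
\end{proof}

\subsection{The isotypic line}
Let $\Delta'\subset\Delta\times H$ be the subgroup on which $\chi$ takes values of order prime to $p$. Since $M$ kills the $p$-part of $\Delta$, we have $\Delta\times H=\Delta'\times H$. Put
\[
V=V_\chi=\{y\in\Pi L_n:\ \chi(\delta)\delta y=y\text{ for all }\delta\in\Delta'\}.
\]
The characters of $G_n$ which occur in $V$ are exactly the conjugates of $\chi^{-1}$ over $\bK$. By the normal basis theorem, $V$ is a line over $\bQ(\mu_{p^m})$, acting through $\Gamma_1$. The map $R$ identifies it with a $\bQ(\mu_{p^m})$-line in $\C_p$.

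Let $\ord$ be the normalised valuation of $L_n$, let $e_n=\ord p$, and put $\cS=\ord(V\smallsetminus0)$. The sets $\{y\in V:\ord y\geq i\}$ are lattices over $W[\mu_{p^m}]$. For consecutive elements of $\cS$, their quotient is one-dimensional over $\F$. Hence, for non-zero $y,y'\in V$ with $\ord y'\leq\ord y$,
\begin{equation}\label{count}
v(Ry)-v(Ry')=\frac{\#\{i\in\cS:\ \ord y'<i\leq\ord y\}}{(p-1)p^{m-1}} .
\end{equation}

\begin{prop}\label{exact}
For all non-zero $y\in V$, we have $v(Ry)=v(y)+c_n+o(1)$.
\end{prop}

\begin{proof}
The space $V$ is a vector space over the fixed field of $\Delta\times H$. So $\cS$ is periodic modulo $|\Delta|M$. By \eqref{count}, shifting $\ord y$ by this period changes $v(Ry)-v(y)$ by a constant. The constant is $0$, because $R(py)=pR(y)$. Thus $v(Ry)-v(y)$ varies by at most $|\Delta|M/e_n=o(1)$ on $V\smallsetminus0$. In view of Proposition \ref{lower}, it remains to bound it from above for one $y$.

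Choose $y\in V$ with $v(y)<-v(\fD_{L_n})$ and $v(y)=-v(\fD_{L_n})-o(1)$. There is $x\in\cO_{L_n}$ with $\Tr_{L_n/\bQ}(xy)\notin W$. Put $R'=\sum_{\sigma\in G_n}\chi^{-1}(\sigma)\sigma x$. By Proposition \ref{lower}, $v(R')\geq c_n-o(1)$. The product $R'\cdot Ry$ lies in $\bQ(\mu_{p^m})$, and orthogonality of characters gives
\[
\Tr_{L_n/\bQ}(xy)=p^{-m}\,\Tr_{\bQ(\mu_{p^m})/\bQ}(R'\cdot Ry).
\]
The different of $\bQ(\mu_{p^m})$ has valuation $m-\frac1{p-1}$. Hence $v(R')+v(Ry)<\frac1{p-1}$. By \eqref{diff},
\[
v(Ry)-v(y)\leq\frac1{p-1}-c_n+v(\fD_{L_n})+o(1)=c_n+o(1).\qedhere
\]
\end{proof}

The next lemma allows for coefficient fields which are ramified over $\bQ$, even when $p$ divides $|\Delta|$.

\begin{lm}\label{approx}
For every $\epsilon>0$ there is $\epsilon'>0$ with the following property for large $n$. If $y\in\Pi L_n$ satisfies $v(\chi(\delta)\delta y-y)\geq v(y)+\epsilon$ for all $\delta\in\Delta$, then there is $y'\in V$ with $v(y'-y)\geq v(y)+\epsilon'$.
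\end{lm}

\begin{proof}
The first ramification break of $H$ is the break of its quotient of order $p$. By \eqref{diff}, the different of the corresponding extension has valuation $1+o(1)$. So the break is at least a fixed positive multiple of $e_n$. Thus $v(\chi(h)hy-y)-v(y)$ is bounded below by a positive constant for $h\in H$. After decreasing $\epsilon$, the hypothesis therefore holds for all $\delta\in\Delta'$.

The group $\Delta'$ acts on $L_n^H$ as $\Delta$ does. By Tate's theorem, there is $x\in L_n^H$ with $\sum_{\delta\in\Delta'}\delta x=1$ and $v(x)\geq-o(1)$. Then $y'=\sum_{\delta\in\Delta'}\chi(\delta)\delta(xy)$ lies in $V$, and
\[
y'-y=\sum_{\delta\in\Delta'}\delta(x)\big(\chi(\delta)\delta y-y\big).\qedhere
\]
\end{proof}

\section{Non-triviality modulo $p$}

In this section we prove the three theorems of the introduction.

\subsection{The valuation formula}

\begin{proof}[Proof of Theorem A]
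It suffices to compute the limit along each non-principal ultrafilter $\cU$ on which $s(\nu)=s$. Let $\cO=W[\pi]$ be the ring of integers of a finite extension of $\bQ$ over which $f$ and $\eta$ are defined, with $\pi$ a uniformiser. We suppose first that $f_\eta^s\neq0$, and scale $f$ so that $\mu^s(f,\eta)=0$.

\emph{Step 1: decomposition of the sum.}
Let $p^d$ be the index of $\Gamma_1$ in $\Gamma$, and let $\gamma_0\in\cG$ lift a generator of $\Gamma$. For $0\leq i<p^d$ and $z\in\cT/\cT_0$, choose an idele $\tau_{iz}a_{iz}$ representing an element of $\gamma_0^iz$. Here $\tau_{iz}$ is prime to $p$ and $a_{iz}$ lies in the image of $\psi$. By \eqref{sum} and \eqref{gal},
\begin{equation}\label{dec}
\AJ(f,\chi)=\sum_{i=0}^{p^d-1}\nu(\gamma_0)^iR(y_i),\qquad
y_i=\sum_{z\in\cT/\cT_0}\eta(\tau_{iz}a_{iz})\,Y_n(f_\eta|\tau_{iz},a_{iz}).
\end{equation}
The coefficients $\eta(\tau_{iz}a_{iz})$ are $p$-adic units. We view $y_i$ in $\cO\otimes_W\Pi L_n$ and extend $R$ linearly. Since $\Delta$ maps to $\cT$, we have $\chi(\delta)\delta y_i=y_i$ for $\delta\in\Delta$.

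Write $y_i=\sum_b\pi^b\otimes y_{ib}$ in the power basis of $\cO$ over $W$. The operator $g\mapsto g^s$ is defined over $W$. So each coordinate $g$ of $f_\eta|\tau_{iz}$ in this basis has $g^s$ integral. By Proposition \ref{limit},
\begin{equation}\label{int}
v(y_{ib})\geq v(P_n)-o(1).
\end{equation}

\emph{Step 2: the limit of $y_{i0}/P_n$ is a unit for some $i$.}
Its reduction is a sum over $z$ of the terms given by Proposition \ref{limit}. Divide all of them by a fixed $(p-1)$-th root of $\Ha(x_\infty)^w$. By \eqref{hasse}, the term indexed by $z$ becomes a non-zero constant times a value of the function
\[
\theta^{-1-j}(f_\eta|\tau_{iz})^s\bmod\pi
\]
on the Igusa tower. The value is taken at a point above the generic point $[a_{iz}]$ of the component of $\bar x$. So the term is algebraic over $[a_{iz}]^*F_X$.

Suppose that $(f_\eta|\tau_{iz})^s$ is non-zero modulo $\pi$ above the component of $\bar x$. By (cc), it is an eigenvector of $\Z_p^\times$, so it is non-zero on every Igusa component there. Being depleted, the function above is then non-constant, and the term is transcendental over $\F$. In the opposite case the term is zero.

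For fixed $i$, the $a_{iz}$ are pairwise distinct modulo $K^\times\Q_p^\times$. Indeed, an element of $K^\times\Q_p^\times$ placed at $p$ has the same class in $\cG$ as a prime-to-$p$ idele. By Theorem \ref{indep}, the sum over $z$ is non-zero as soon as one term is.

It remains to find one non-zero term. The form $f_\eta^s$ is non-zero modulo $\pi$ on some component. If $p$ ramifies in $K$, then the norms of prime-to-$p$ ideles of $K$ act transitively on the components. If $p$ is unramified, their orbits are the two fibres of $\varepsilon$. In that case $f_\eta^s$ is supported on the fibre $\varepsilon=s$, which contains $\bar x$ by \eqref{eps}. In both cases, \eqref{hecke} gives $\tau\in\A_{K,f}^{(p)\times}$ such that $(f_\eta|\tau)^s$ is non-zero modulo $\pi$ on the component of $\bar x$.

The class of $\tau$ in $\cG$ lies in $\tau_{iz}a_{iz}\cT_0\Gamma_1$ for some $(i,z)$. Hence $\tau=\tau_{iz}\tau_0\alpha^{(p)}$, where $\tau_0$ represents an element of $\cT_0$ and $\alpha\in K^\times$ is a unit at $p$. Now $\tau_0$ multiplies $f_\eta$ by a unit, and $\alpha^{(p)}$ acts trivially on the components. So the term indexed by $(i,z)$ is non-zero.

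\emph{Step 3: conclusion.}
Let $I\neq\emptyset$ be the set of indices $i$ for which the limit in Step 2 is a unit. For $i\in I$, we have $v(y_{i0})=v(P_n)+o(1)$. By \eqref{int} and the relation $\chi(\delta)\delta y_i=y_i$, Lemma \ref{approx} applies to $y_{i0}$ and gives an approximation $y_i'\in V$. By Proposition \ref{lower}, there is $\epsilon>0$ such that
\[
v\Big(\AJ(f,\chi)-\sum_{i\in I}\nu(\gamma_0)^iR(y_i')\Big)\geq v(P_n)+c_n+\epsilon
\]
for $\cU$-almost all $\nu$.

By Proposition \ref{exact}, each $R(y_i')$ has valuation $v(P_n)+c_n+o(1)$. These numbers lie on one $\bQ(\mu_{p^m})$-line. The root of unity $\nu(\gamma_0)$ has order $p^{m+d}$. So its powers $\nu(\gamma_0)^i$, for $i<p^d$, form a basis of $W[\mu_{p^{m+d}}]$ over $W[\mu_{p^m}]$. The valuation of the sum over $I$ therefore exceeds the least valuation of its terms by less than $1/((p-1)p^{m-1})$. We conclude that
\[
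v(\AJ(f,\chi))=v(P_n)+c_n+o(1).
\]
By \eqref{rho}, this is the asserted formula.

Finally, if $f_\eta^s=0$, then \eqref{int} holds for every multiple of $f$. Proposition \ref{lower} then shows that the limit is $\infty$.
\end{proof}

\subsection{$\mu$-invariants}

\begin{proof}[Proof of Theorem B]
We denote reduction by a bar, and suppose that (a) fails.

We first show that $\bar f^\flat\neq0$. We have $f^\flat=f-\mathsf V\mathsf Uf$ for the usual operators on $p$-adic modular forms (cf.~\cite[\S3.6 and Prop.~4.17]{Br}). Since $k\geq2$, we have $\mathsf U\bar f=\bar a_p\bar f$. Thus $\bar f^\flat=0$ would give $\bar f=\bar a_p\mathsf V\bar f$. Up to a diamond operator, $\mathsf V$ is pull-back by Frobenius, which multiplies the degree of a function on an Igusa curve by $p$. So $\bar f$ would be locally constant, contrary to our assumption.

Next we show that $\bar f_\eta^\flat\neq0$. As $c=1$, the group $\cT_0$ is the elementary $2$-group with basis the uniformisers $\varpi_l$ at the ramified primes $l\neq p$. Hence
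\[
f_\eta=f\,\Big|\prod_l\big(1+\eta(\varpi_l)\varpi_l\big).
\]
It suffices to see that the factor at $l$ kills no non-zero depleted mod $p$ form $g$ of level prime to $l$. If it did, $g$ would be invariant under the stabilisers in $\SL_2(\Q_l)$ of two adjacent vertices of the tree. These generate $\SL_2(\Q_l)$. The orbit of a geometric generic point under this group is infinite, whereas a rational function takes a transcendental value only finitely often. So $g$ would be locally constant, and hence zero.

Now suppose that $\bar f_\eta^s=0$ for some $s$. Assume first that a prime $l\neq p$ ramifies in $K$, so that $\varepsilon$ takes both values. The form $f_\eta$ comes from a geometrically connected curve. The same holds for the two parts of $f_\eta^\flat$ on which $\kappa_p(\xi)=\pm1$. Each part agrees with $f_\eta^s$ on one fibre of $\varepsilon$, so each vanishes modulo $p$ everywhere. This contradicts $\bar f_\eta^\flat\neq0$.

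Thus $K$ is unramified outside $p$. Then $f_\eta=f$ and $\bar f^{-s}\neq0$. For an inert prime $l\nmid N^+N^-$, \eqref{hecke} gives
\[
\bar a_l\,\bar f^{-s}=T_l(\bar f^{s})=0 .
\]
So (b) holds.

For the last assertion, suppose that (a) holds. On a modular curve, $\bar f$ would then be zero, as it vanishes at the cusps. If $t=0$, then $\bar f^{p-1}$ is a non-zero multiple of the $k$-th power of the Hasse invariant. Since the Hasse invariant has simple zeros, $p-1$ divides $k$.
\end{proof}

\subsection{$\lambda$-invariants}
Let $p$ be odd and inert, and let $t=0$. Then
\[
|\Delta|=p+1,\qquad m=n-1,\qquad e_n=(p+1)p^{n-1}.
\]
We use the following theorem of \cite[\S2]{BKO}. Consider a totally ramified $\Z_p$-extension of an unramified extension of $\Q_p$. For a uniformiser $\alpha$ of its $m$-th layer and a character $\chi$ of order $p^m>1$, the resolvent $\sum_\sigma\chi(\sigma)\sigma\alpha$ has valuation $(m+1)/2$. In our setting, this gives a uniformiser $\alpha$ of $L_n^\Delta$ with $v(R\alpha)=n/2$.

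\begin{proof}[Proof of Theorem C]
Throughout, $n$ is large and $(-1)^n=s$.

We first sharpen Proposition \ref{exact}. Let $\sigma$ generate $\Gal(L_n/L_{n-1})$. Its ramification break is $b_n=(p+1)(p^{n-1}-1)/(p-1)$. The space $V$ is the $\eta^{-1}$-eigenspace of $\Delta$ in $(\sigma-1)L_n$. Fix a non-zero $\eta^{-1}$-eigenvector $\varpi\in L_1$, and put $y^\circ=\varpi(\sigma-1)\alpha\in V$. Then $\ord y^\circ=\ord\varpi+p+1+b_n$, and
\[
v(Ry^\circ)-v(y^\circ)=\frac n2+\frac1{p-1}-\frac{p+1+b_n}{e_n}=\frac n2-\frac{p-2}{(p-1)p^{n-1}} .
\]
The operator $\sigma-1$ raises orders prime to $p$ by exactly $b_n$. Moreover, $V$ has dimension $p-1$ over $L_{n-1}^\Delta$. It follows that
\[
\cS=\{i:\ i\not\equiv b_n\bmod p,\quad i\equiv\ord y^\circ\bmod p+1\}.
\]
Modulo $p(p+1)$, both $\cS$ and $\ord y^\circ$ are independent of $n$. By \eqref{count}, for non-zero $y\in V$,
\begin{equation}\label{sharp}
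v(Ry)=v(y)+\frac n2+\frac{C(\ord y)}{p^n},
\end{equation}
where $C$ is a rational-valued function on $\Z/p(p+1)$, independent of $n$ and $\nu$.

We now return to the proof of Theorem A, with $\mu^s(f,\eta)=0$. The reduction of $\varphi_{n+2}$ is $p$ times that of $\varphi_n$, up to isomorphism. Multiply the prime-to-$p$ level structure of $x_n$ by a suitable power of $p$. By (cc), this changes $\AJ(f,\chi)$ only by a root of unity. In this way we arrange that $\bar x$ and its action of $K$ are independent of $n$.

Since $\eta(\Delta)\subset W$, the elements $y_{i0}$ lie in $V$. They depend on $n$ but not otherwise on $\nu$. Write
\[
\sum_i\nu(\gamma_0)^iR(y_{i0})=\sum_{i<p^d}(\nu(\gamma_0)-1)^iR(z_i),\qquad z_i=\sum_{i'\geq i}\binom{i'}{i}y_{i'0}.
\]
By Proposition \ref{limit}, the limit of $z_i/P_n$ reduces to an element $h_i\in\F((u))$ which is independent of the ultrafilter, up to sign. By Step 2, some $h_i$ is non-zero. The terms with $h_i=0$, and those coming from $y_{ib}$ with $b>0$, have valuation at least $v(P_n)+n/2+\epsilon$ for a fixed $\epsilon>0$. They may be ignored.

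Suppose that $h_i\neq0$. Then $z_i/P_n$ is congruent, modulo a fixed positive power of $p$, to the value at $u_n$ of a lift of $h_i$. Since $u_n$ is a uniformiser of $L_n$,
\[
\ord z_i=\ord P_n+\ord_uh_i .
\]
By \eqref{rho}, $\ord\rho_n=(p^n-1)/(p-1)$. So $\ord z_i$ is independent of $n$ modulo $p(p+1)$. Also $v(\nu(\gamma_0)-1)=1/((p-1)p^{n+d-2})$. By \eqref{sharp}, the $i$-th term thus has valuation
\[
v(P_n)+\frac n2+\frac{\lambda_i}{p^n}
\]
for a constant $\lambda_i\in\Q$.

These valuations are distinct modulo the value group of $\bQ(\mu_{p^m})$, because the $R(z_i)$ lie on one line over that field. So $v(\AJ(f,\chi))$ is the least of them. By \eqref{rho}, the theorem holds with $\lambda^s=\min_i\lambda_i-w\varrho$.
\end{proof}

\end{document}
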